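\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Htr}{H^2_{\mathrm{tr}}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
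\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}

\title[Algebraic cycles in small transcendental rank]{Algebraic cycles on hyper-K\"ahler varieties of small transcendental rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyper-K\"ahler variety of $\mathrm{K3}^{[n]}$, $\mathrm{Kum}^n$ or $\mathrm{OG10}$-type whose transcendental lattice has rank at most $6$. We show that the Hodge classes in the subalgebra generated by $H^2(X,\QQ)$ are algebraic. The main step is the algebraicity of the Kuga--Satake correspondence for every K3 surface of Picard rank at least $16$, and for infinitely many five-dimensional families of Picard rank $15$. The conjectures of Hodge and Tate follow for all powers of these surfaces and of the corresponding $\mathrm{K3}^{[n]}$-varieties.
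\end{abstract}

\maketitle

\section{Introduction}

For a hyper-K\"ahler variety $X$, the first test of the Hodge conjecture is the subalgebra $A_2^\bullet(X)\subset H^\bullet(X,\QQ)$ generated by $H^2(X,\QQ)$. Its Hodge classes are governed by the transcendental part $\Htr(X,\QQ)$, a quadratic space under the Beauville--Bogomolov form. They are not known to be algebraic in general, even for the Hilbert square of a K3 surface with real multiplication.

Floccari and Varesco \cite[Theorem 1.1]{FV} proved that they are algebraic when $X$ is of generalized Kummer type. For such $X$ and all its powers, the full Hodge conjecture has since been obtained by Floccari--Fu \cite{FF} and Wen--Wen \cite{WW}. Floccari \cite{Flo} used the same geometry, together with \cite{Mar,Var}, to prove the Hodge conjecture for the powers of any K3 surface whose transcendental part embeds in $\U^{\oplus3}\oplus\langle-m\rangle$ for some $m>0$. Here $\U$ is the hyperbolic plane over $\QQ$. In all these results $\Htr$ has dimension at most $6$, and has Witt index $2$ if its dimension is $6$.

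In this article we show that the bound on the dimension is enough, and that the theorem of Floccari and Varesco holds beyond the generalized Kummer type.

\begin{theorem}\label{thm:main}
Let $X$ be a projective manifold of $\mathrm{K3}^{[n]}$, $\mathrm{Kum}^n$ or $\mathrm{OG10}$-type. Assume that $\dim\Htr(X,\QQ)\leq6$ or, more generally, that
\begin{equation}\label{eq:star}
\Htr(X,\QQ)\ \text{ embeds isometrically in }\ \U^{\oplus4}\oplus\langle-2\rangle.\tag{$*$}
\end{equation}
Then every Hodge class in $A_2^\bullet(X^r)$ is algebraic, for every $r\geq1$.
\end{theorem}

By the Hasse--Minkowski theorem, \eqref{eq:star} is automatic in dimension at most $6$. In particular it holds for every $\mathrm{Kum}^n$-variety. In dimension $7$ it holds exactly for the spaces $\U^{\oplus2}\oplus\langle-2,-a,-b\rangle$ with $a,b>0$. We do not reach the other spaces of dimension $7$, or those of larger dimension, and we do not treat the type $\mathrm{OG6}$.

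Theorem \ref{thm:main} rests on the case of surfaces.

\begin{theorem}\label{thm:K3}
Let $S$ be a projective K3 surface satisfying \eqref{eq:star}, for instance any projective K3 surface of Picard rank at least $16$. Then the Kuga--Satake correspondence of $S$ is algebraic, and the Hodge conjecture holds for all powers of $S$.
\end{theorem}

An example outside the range of \cite{Flo} is $\langle1,-1\rangle\oplus\langle1,-2\rangle\oplus\langle-5,-10\rangle$, which has Witt index $1$ over $\QQ_5$. Each of the three planes has a self-adjoint square root of $17$, so real multiplication by $\QQ(\sqrt{17})$ occurs in this family. Similar examples at other primes show that no finite list of quadratic spaces of dimension at most $8$ accounts for all K3 surfaces of Picard rank $16$.

For the type $\mathrm{K3}^{[n]}$ we obtain the whole cohomology.

\begin{corollary}\label{cor:Hodge}
Let $X$ be a projective manifold of $\mathrm{K3}^{[n]}$-type satisfying \eqref{eq:star}. Then the Hodge conjecture holds for all powers of $X$.
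\end{corollary}

\begin{corollary}\label{cor:Tate}
Let $X$ be a smooth projective variety over a finitely generated subfield of $\CC$, with $X_\CC$ as in Corollary \ref{cor:Hodge}. Then, for every prime $\ell$, the $\ell$-adic cohomology of each power of $X$ is a semisimple Galois representation and satisfies the Tate conjecture.
\end{corollary}

To prove Theorem \ref{thm:K3} we start from extensions of stable sheaves on an abelian surface. They form a Lagrangian in the product of a K3 surface $S$, an abelian fourfold $J$ and two varieties of generalized Kummer type. We compose copies of it in a closed loop, which removes the Kummer factors and leaves a Lagrangian sheaf on $S\times J^{2m}$. The composition need not be transverse, and we use deformation quantization to control its Chern character. A fibrewise Fourier--Mukai transform then gives a hyperholomorphic sheaf. It deforms in two more directions than the original Lagrangian, and these directions yield the new cases.

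The use of Verbitsky's theory \cite{Ver} to transport cycles follows Buskin \cite{Bus} and Markman \cite{Mar}. The transform is the spectral construction of \cite{FMW}. The idea that it takes Lagrangian objects to hyperholomorphic ones goes back to Kapustin and Witten \cite{KW}; see \cite{Bot,HS} for compact examples. A proof of the Kuga--Satake statement for all K3 surfaces, by another method, was announced in \cite{OAI1} and then withdrawn. We use neither that manuscript nor \cite{FF,WW}.

\section{Motives}

We first explain why one non-zero correspondence suffices. Reductions of this kind appear in \cite{Var,Flo,OAI2}.

Let $V$ be a rational quadratic space of signature $(3,5)$. A \emph{period} is an oriented positive plane $p\subset V_\RR$. It defines an element $\mu_p\in\so(V_\CC)$, acting by $\pm2$ on the two isotropic lines of $p_\CC$ and by $0$ on $p^\perp$. A \emph{spin module} is a rational representation $W$ of $\so(V)$ such that $W_\CC$ is a sum of copies of the half-spin representations $\Delta_\pm$. It is a module over the even Clifford algebra $C^+(V)$. The eigenvalues of $\mu_p$ on $W_\CC$ are $\pm1$. Fixing a lattice in $W$, we get a complex torus $B_p$ with $H^1(B_p,\QQ)=W$.

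Suppose that $p$ is the period of a projective K3 surface $S$ with $T=\Htr(S,\QQ)\subset V$. The Kuga--Satake variety of $S$ has first cohomology $C^+(T)$, and the Kuga--Satake correspondence is the map $T\to\End(C^+(T))$, $x\mapsto(a\mapsto xax_0)$, for a fixed non-isotropic $x_0\in T$. Since $W$ is a $C^+(T)$-module, $B_p$ is an abelian variety.

\begin{proposition}\label{prop:motives}
In this situation, let $\alpha\colon V\to\bigwedge^2W$ be a non-zero $\so(V)$-equivariant map. Assume that its restriction $T\to H^2(B_p,\QQ)$ is induced by an algebraic cycle on $S\times B_p$. Then the conclusions of Theorem \ref{thm:K3} hold for $S$.
\end{proposition}

\begin{proof}
The standard conjectures hold for surfaces and abelian varieties, so the homological motives of $S$ and $B_p$ generate a semisimple Tannakian category \cite{And}. Consider the subgroup of its Tannakian group which acts trivially on $\QQ(1)$. A rational class of even degree on $S^a\times B_p^b$ is algebraic if and only if this subgroup fixes it. Let $g$ be a complex point of the subgroup, and let $\bar g$ be its action on $T_\CC$, extended to $V_\CC$ by the identity on $T^\perp$.

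The Hodge classes in $W\otimes W$ and in $\End(W)$ are algebraic. Hence $g\alpha=\alpha\bar g$, and $g$ preserves every $\so(V)$-invariant form on $W_\CC$. Let $\mathfrak h\subset\so(T)\subset C^+(T)$ be the Lie algebra of the Hodge group. By the double commutant theorem, $g$ acts on $W_\CC$ as an element $\tilde g$ of the subalgebra of $C^+(T_\CC)$ generated by $\mathfrak h$.

The representation $V_\CC$ occurs once in $\Delta_+\otimes\Delta_-$ and does not occur in $\Delta_\pm\otimes\Delta_\pm$. So both $\Delta_\pm$ occur in $W_\CC$, and $W$ is a faithful $C^+(V)$-module. Use an invariant non-degenerate symmetric form to view $\alpha(x)$ as a skew endomorphism of $W_\CC$. It then consists of the two Clifford multiplications $x\colon\Delta_\pm\to\Delta_\mp$, tensored with fixed non-zero maps of multiplicity spaces. Therefore
\[
\tilde g\,x\,\tilde g^{-1}=\bar g(x)\quad\text{in }C(V_\CC),\qquad x\in V.
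\]
The module $C^+(T)$ is a summand of a power of $W$, so $g$ acts on it as left multiplication by $\tilde g$. The displayed identity says that $g$ fixes the Kuga--Satake correspondence, which is thus algebraic.

Let $E=\End_{\mathrm{Hdg}}(T)$. By \cite{Zar}, either $E$ is a CM field and the Hodge group is the centralizer of $E$ in $\mathrm O(T)$, or $E$ is totally real and the complex Hodge group is $\prod_\tau\mathrm{SO}(T_\tau)$, where the $T_\tau$ are the eigenspaces of $E$. In both cases $E\otimes\CC$ is spanned by isometries. These act on $C(T_\CC)$ fixing $\mathfrak h$, hence fixing $\tilde g$. So $\bar g$ commutes with $E$. In the totally real case the volume element of $C(T_\tau)$ commutes with $\mathfrak h$, hence with $\tilde g$, so $\det(\bar g|_{T_\tau})=1$. Thus $\bar g$ lies in the Hodge group, and $g$ fixes all Hodge classes on powers of $S$.
\end{proof}

\section{Quantization}

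Let $(Y,\sigma)$ be a holomorphic symplectic manifold of dimension $2n$. A \emph{quantization} of $Y$ is a DQ-algebroid $\cA$ over $\CC[[\hbar]]$ in the sense of \cite{KS}, with Poisson bivector $\sigma^{-1}$, together with an identification of $\cA/\hbar\cA$ with $\cO_Y$. The opposite algebroid quantizes $(Y,-\sigma)$. We write $\gr$ for derived reduction modulo $\hbar$. We use the following results.

\begin{enumerate}[label=(Q\arabic*),leftmargin=*]
\item There is a canonical quantization, compatible with products and local isomorphisms \cite{PS}. Twisting it by the gerbe of square roots of a line bundle $\cL$ gives a quantization $\cA_{Y,\cL}$.
\item Let $Z\subset Y$ be a closed Lagrangian submanifold with $c_1(K_Z)\equiv c_1(\cL)|_Z$ modulo $2$. Then there is a coherent $\cA_{Y,\cL}$-module without $\hbar$-torsion whose reduction is a line bundle on $Z$ \cite{DS}.
\item An $\hbar$-complete module without $\hbar$-torsion is coherent if its reduction is. A bounded coherent complex has the same support as its reduction. Duality, exterior products and convolution along compact factors preserve bounded coherent complexes and commute with $\gr$ \cite[Chapters 1--3]{KS}.
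\item Let $Y$ be projective. There are $\xi\in H^1(T_Y)$ and $b\in H^2(\cO_Y)$, depending only on $\cA$, with the following property. If a coherent sheaf $F$ is, on a Zariski open set $U$, the reduction of a coherent $\cA/\hbar^2$-module which is flat over $\CC[\hbar]/\hbar^2$ on $U$, then
\[
(\sigma^{-1}+\xi+b)\,\lrcorner\,\bigl(\ch(F)\sqrt{\td_Y}\bigr)=0\quad\text{in }\textstyle\bigoplus H^j(U,\Omega^i).
\]
\end{enumerate}
The last statement combines three facts. The deformation $\cA/\hbar^2$ has a class $u\in HH^2(Y)$, whose image in $\Ext^2(F|_U,F|_U)$ is the obstruction to lifting $F|_U$ \cite{Low,Tod}. The semiregularity map sends this obstruction to the cap product of $u$ with the Chern character \cite{BF}. The Hochschild--Kostant--Rosenberg isomorphisms twisted by $\sqrt{\td}$ turn the cap product into contraction \cite{CRV}.

From now on $Y$ is projective. A \emph{lattice} is a coherent $\cA$-module $M$ without $\hbar$-torsion and with isotropic support. Its \emph{cycle} $[M]$ is the $n$-dimensional cycle of the sheaf $\gr M$.

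\begin{lemma}\label{lem:dual}
If $M$ is a lattice, then $M^*=\mathcal Ext^n_\cA(M,\cA)$ is a lattice over $\cA^{\mathrm{op}}$ with the same cycle, and $\gr M^*$ is pure of dimension $n$.
\end{lemma}

\begin{proof}
Since $\mathcal Ext^{n-1}(\gr M,\cO_Y)=0$, there is an exact sequence
\[
0\to M^*\xrightarrow{\hbar}M^*\to\mathcal Ext^n(\gr M,\cO_Y)\to\mathcal Ext^{n+1}_\cA(M,\cA).
\]
The third term is pure, with cycle $[M]$. The last term modulo $\hbar$ embeds in $\mathcal Ext^{n+1}(\gr M,\cO_Y)$, so it is supported in dimension less than $n$.
\end{proof}

An \emph{almost immersed Lagrangian} is a finite morphism $\iota\colon Z\to Y$, where $Z$ is a local complete intersection of pure dimension $n\geq4$, such that the complement $Z^0$ of a finite set is smooth and $\iota|_{Z^0}$ is a Lagrangian immersion.

\begin{lemma}\label{lem:quantize}
If moreover $c_1(K_Z)=\iota^*c_1(\cL)$, then $\iota_*[Z]$ is the cycle of a lattice over $\cA_{Y,\cL}$.
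\end{lemma}

\begin{proof}
Apply (Q2) in a tubular neighbourhood of $Z^0$ which maps to $Y$ by a local isomorphism. We get an $\iota^{-1}\cA_{Y,\cL}$-module $M^0$ on $Z^0$ whose reduction is a line bundle. Small punctured neighbourhoods of the missing points have $H^1(\cO)=0$ by depth, and $H^2(\ZZ)=0$ because their links are $2$-connected \cite{Ham}. So the line bundle extends to $Z$, and $R^1j_*\gr M^0=0$ for the inclusion $j\colon Z^0\to Z$. The sheaves $j_*(M^0/\hbar^i)$ therefore form a surjective system whose graded pieces are the extended line bundle. By (Q3), the direct image of their limit is the required lattice.
\end{proof}

Let $\pi\colon Y\to Q$ be a surjection onto a projective manifold of dimension $n$, and let $\eta$ be the pull-back of a rational ample class. For $\beta\in H^{1,1}(Y)$ and a sheaf $F$ with isotropic support, put
\[
v(F)=e^\beta\ch(F)\sqrt{\td_Y}=\sum_iv_i(F),\quad v_i(F)\in H^{i,i}(Y),\qquad d(F)=\int_Yv_{n+1}(F)\,\eta^{n-1}.
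\]
Compare \cite{BG} for the first part of the next lemma.

\begin{lemma}\label{lem:pure}
One can choose $\beta\in\NS(Y)_\QQ$, depending only on $\cA$, so that:
\begin{enumerate}[label=(\roman*)]
\item $v(\gr M)=[M]$ for every lattice $M$;
\item $d(F)=0$ whenever $F$ has isotropic support and lifts as in \textup{(Q4)} on $U=\pi^{-1}(Q^0)$, where $Q\setminus Q^0$ has codimension at least $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ denote contraction with $\sigma^{-1}$. The commutator of $\Lambda$ with multiplication by $\beta\in H^{1,1}(Y)$ is contraction with the corresponding class in $H^1(T_Y)$. So for a suitable complex $\beta$, conjugation by $e^\beta$ removes $\xi$ from (Q4), which becomes $(\Lambda+b')v(F)=0$ on $U$, with $b'\in H^2(\cO_Y)$. The support is isotropic, so $\sigma\cdot v(F)=0$. Multiplying by $\sigma$ gives $[\sigma,\Lambda]v(F)=0$. But $[\sigma,\Lambda]$ acts on $\Omega^i$ as a non-zero multiple of $i-n$. Hence $v_i(F)|_U=0$ for $i\neq n$. For $U=Y$ this is (i). It also gives (ii), since $\eta^{n-1}$ is a multiple of the pull-back of the class of a complete curve in $Q^0$.

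To make $\beta$ rational, apply a $\QQ$-linear retraction $\CC\to\QQ$ to its coefficients and project to $\NS(Y)_\QQ$ along the transcendental part. The equations $d(F)=0$ and $v_{n+1}(\gr M)=0$ are affine in $\beta$ and otherwise involve only rational Hodge classes, so they hold for the new class $\beta'$. The second one gives $(\beta-\beta')[M]=0$. Thus $e^{-\beta}[M]=e^{-\beta'}[M]$, and (i) holds for $\beta'$.
\end{proof}

\begin{proposition}\label{prop:Langton}
For every lattice $M$ there is a pure $n$-dimensional sheaf $F$ with cycle $[M]$, such that $v(F)=[M]$ and $d(F')\leq0$ for all $F'\subset F$.
\end{proposition}

\begin{proof}
We adapt Langton's argument \cite{Lan}. The function $d$ is additive and has discrete values. On a sheaf of dimension less than $n$ it is non-negative, and it vanishes exactly when the image of the support in $Q$ has codimension at least $2$. As $\eta$ is nef, $d$ is bounded above on the subsheaves of a fixed sheaf. A sum of subsheaves attaining the maximum attains it too, so there is a largest one.

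By Lemma \ref{lem:dual}, applied twice, there are lattices with cycle $[M]$ and pure reduction. Replace $M$ by one of them for which the maximum $d_0\geq0$ of $d$ on subsheaves of $F=\gr M$ is smallest. Among these, minimize the sum of the generic lengths of the largest maximizer $F'$. Every non-zero subsheaf of $F/F'$ has $d<0$, so $F/F'$ is pure.

Let $M_1\subset M$ be the preimage of $F'$. Its reduction is pure, as it sits in a sequence
\[
0\to F/F'\to\gr M_1\to F'\to0.
\]
By minimality of $d_0$, its largest maximizer $F_1'$ injects into $F'$ and has $d(F_1')=d_0$. By the second minimality, $F'/F_1'$ has dimension less than $n$. Hence $F_1'=F'$ on an open set $U$ as in Lemma \ref{lem:pure}(ii). Let $M_2\subset M_1$ be the preimage of $F_1'$. On $U$, multiplication by $\hbar$ is an isomorphism $M/M_1\to M_1/M_2$. So $M/M_2$ is flat over $\CC[\hbar]/\hbar^2$ there, with reduction $F/F'$. The lemma gives $d(F/F')=0=d(F)$, whence $d_0=0$.
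\end{proof}

\section{A Lagrangian correspondence}\label{sec:lagrangian}

Fix an integer $k\geq3$ and an abelian surface $A$ with $\NS(A)=\ZZ H$, where $H$ is ample and $H^2=18k+4$. In the Mukai lattice $H^{\mathrm{ev}}(A,\ZZ)$ consider
\[
w_1=(3,-H,3k),\qquad w_2=(1,0,-k),\qquad w_3=w_1+w_2.
\]
Then $w_1^2=4$, $w_2^2=2k$ and $(w_1,w_2)=0$. The rational orthogonal complement of $w_1,w_2$ is
\[
T\cong\U^{\oplus2}\oplus\langle-4,-2k\rangle.
\]

We recall some results of Mukai and Yoshioka \cite{Yos}. Semistable sheaves with vector $w_i$ are slope stable. They form a projective manifold $\mathsf M_i$ of dimension $w_i^2+2$, which is a fine moduli space for $i=1,2$. The Mukai homomorphism $\theta_i\colon w_i^\perp\to H^2(\mathsf M_i,\ZZ)$ sends the $2$-form $\sigma_A$ to Mukai's symplectic form. The determinants of a sheaf and of its Fourier--Mukai transform define the Albanese map of $\mathsf M_i$, which is additive in exact sequences. The group $\bA=A\times\hat A$ acts on $\mathsf M_i$, and it translates the Albanese variety through an isogeny $\varphi_i$.

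Let $K_i$ be an Albanese fibre, where $K_3$ lies over the sum of the points chosen for $K_1$ and $K_2$. Then $K_2$ and $K_3$ are of generalized Kummer type, of dimensions $2k-2$ and $2k+2$, and $\theta_i$ identifies $w_i^\perp$ isometrically with $H^2(K_i,\ZZ)$ for $i=2,3$. The fibre $S=K_1$ is a K3 surface, and $\theta_1\colon w_1^\perp\to H^2(S,\ZZ)$ multiplies the form by $2$. Indeed, Yoshioka's deformations and Fourier--Mukai transforms reduce this to the vector $(1,0,-2)$, for which the fibre is the Kummer surface.

Let $J\subset\bA^2$ be the identity component of the kernel of $(b_1,b_2)\mapsto\varphi_1(b_1)+\varphi_2(b_2)$. As $\varphi_1+\varphi_2=\varphi_3$, it is complementary to the diagonal up to isogeny. Put
\[
Y_0=S\times J\times K_2,\qquad Y_1=Y_0\times K_3.
\]
The actions give a map $Y_0\to\mathsf M_1\times\mathsf M_2$, and a finite \'etale map $Y_0\times\bA\to\mathsf M_1\times\mathsf M_2$. For $x\in T$, let $\kappa(x)\in H^2(Y_1,\QQ)$ be the pull-back of $\theta_1(x)+\theta_2(x)-\theta_3(x)$, and let $\kappa_J(x)$ be its component on $J$.

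We describe $J$ by spinors, as in \cite{Mar}. The space $H_1(\bA,\QQ)=H_1(A,\QQ)\oplus H^1(A,\QQ)$ acts on $H^\bullet(A,\QQ)$ by Clifford multiplication. By triality it is a half-spin representation of $\so(H^{\mathrm{ev}}(A,\QQ))$. The family of translates of a sheaf of class $w_i$ has Chern character $\exp(\epsilon)w_i$ up to a factor from $\bA$, where $\epsilon\in H_1(\bA)\otimes H^1(\bA)$ is the identity. So, up to universal signs, $\varphi_i$ is $s\mapsto sw_i$ on first homology, and $\theta_i(x)$ pulls back to the form $(s,s')\mapsto(x,ss'w_i)$ on $\bA$. In particular
\[
H_1(J,\QQ)=\{(s_1,s_2):s_1w_1+s_2w_2=0\}.
\]
This space is stable under $\so(T)$, and $\kappa_J$ is equivariant. It is orthogonal to the diagonal for the symplectic form of $\bA^2$, so $\kappa_J(\sigma_A)$ is symplectic. Hence $\kappa(\sigma_A)$ is a symplectic form on $Y_1$.

As a module over $\so(T_\CC)\cong\mathfrak{sl}_4$, we have $H^1(J,\CC)=\Delta\oplus\Delta^\vee$ with $\dim\Delta=4$. The map $\kappa_J$ takes values in $\bigwedge^2\Delta\oplus\bigwedge^2\Delta^\vee$. Both its components are non-zero, since $\kappa_J(\sigma_A)$ has rank $4$.

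\begin{lemma}\label{lem:Z}
There are an almost immersed Lagrangian $\iota\colon Z\to Y_1$ and a divisor class $\Theta=h_S+h_J+h_2$ on $Y_0$ such that $\iota^*\kappa(T)=0$, $c_1(K_Z)=\iota^*\Theta$, and $[Z]$ pushes forward to $\Theta$ on $Y_0$. Moreover $h_S=\pm\theta_1(w_2)$ and $h_J\neq0$.
\end{lemma}

\begin{proof}
There is no stable sheaf with vector $w_1+(0,0,l)$ for $l>0$, since this vector has negative square. So the sheaves in $\mathsf M_1$ are locally free. Consider a non-split extension
\begin{equation}\label{eq:ext}
0\to F_1\to F_3\to F_2\to0,\qquad F_1\in\mathsf M_1,\ F_2\in\mathsf M_2.
\end{equation}
A destabilizing subsheaf of $F_3$ would have $c_1\in\ZZ_{\geq0}H$. It would meet $F_1$ trivially and map onto a subsheaf of finite colength of $F_2$. As $F_1$ is locally free, the extension would split. So $F_3\in\mathsf M_3$. Conversely, let $F_3\to F_2$ be any non-zero map with $F_3\in\mathsf M_3$ and $F_2\in\mathsf M_2$. By stability its cokernel has finite length $l$, and its kernel is stable with vector $w_1+(0,0,l)$. So $l=0$ and we get a sequence \eqref{eq:ext}.

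We have $\Hom(F_2,F_1)=0$ and $\chi(F_2,F_1)=0$. Hence $R\Hom(F_2,F_1)$ is represented on $\mathsf M_1\times\mathsf M_2$ by a map $E_1\to E_2$ of bundles of equal rank, in degrees $1$ and $2$. The sequences \eqref{eq:ext} are parametrized by the zero scheme $P\subset\PP(E_1)$ of $\cO(-1)\to E_2$. Let $Z$ be the pull-back of $P$ to $Y_0$. Then $Z\times\bA\to P$ is finite \'etale, and $F_3$ defines a map $Z\to K_3$. This gives $\iota$. Every component of $Z$ has dimension at least $2k+3=\frac12\dim Y_1$.

Additivity of Chern characters gives $\iota^*\kappa(T)=0$. Additivity of the trace shows that the image of each Zariski tangent space of $Z$ is isotropic. So wherever $\iota$ is unramified, $Z$ is smooth of dimension $2k+3$ and $\iota$ is a Lagrangian immersion.

We claim that there are only finitely many ramification points. The fibres of $P\to\mathsf M_2\times\mathsf M_3$ are the projective spaces $\PP\Hom(F_3,F_2)$. So at a ramification point of $P\to\prod\mathsf M_i$ there is a line in such a fibre whose map $u\colon\PP^1\to\mathsf M_1$ ramifies. For any line, $u$ is given by a sequence
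\[
0\to\mathcal F\to F_3\boxtimes\cO\to F_2\boxtimes\cO(1)\to0\quad\text{on }A\times\PP^1,
\]
and therefore $\deg u^*\theta_1(x)=\pm(x,w_2)$. The vectors $w_1,w_2$ span a primitive sublattice of a unimodular lattice, so this degree is $1$ for some integral $x\in w_1^\perp$. Thus $u$ is birational onto a rational curve, which lies in a translate of $S$. The lines form a bounded family and $S$ is not uniruled, so there are finitely many maps $u$ up to translation and reparametrization. Finally, $u$ determines the line, because the displayed sequence is the Beilinson resolution of $\mathcal F$, and the twist of $\mathcal F$ by $\cO_{\PP^1}(i)$ is fixed by its Chern character. So the ramification points form finitely many $\bA$-orbits in $P$, which proves the claim.

It follows that $\iota$ is finite and that $Z$ is a local complete intersection of the expected dimension. Let $\Theta$ be the pull-back of $c_1(E_2)-c_1(E_1)$. Adjunction and the projective bundle formula give the assertions on $K_Z$ and $[Z]$, and $h_S=\pm\theta_1(w_2)$ by definition. On $\bA^2$, the determinant of the rank zero complex $R\Hom(b_2F_2,b_1F_1)$ is pulled back by $b_1-b_2$ from a line bundle on $\bA$. Its class on $\hat A$ is the Fourier transform of $\pm H$, so it is non-zero. The difference map $J\to\bA$ is an isogeny, whence $h_J\neq0$.
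\end{proof}

For a period $[\sigma]$ of $T$ near $[\sigma_A]$, deform $S,K_2,K_3$ to have periods $\theta_i(\sigma)$, and deform $J$ through the action of $\so(T)$. Then $\kappa(\sigma)$ is the class of a symplectic form on the deformation of $Y_1$. The first three factors stay projective by Huybrechts' criterion, and $J$ is an isogeny factor of a Kuga--Satake variety. The Lie algebra $\so(T)$ acts by derivations on the cohomology of each factor, and $\so(T_\CC)$ contains the operator $\mu$ acting as $i-j$ on $H^{i,j}$ \cite{LL}. For very general $\sigma$, it is the Lie algebra of the Hodge group.

\begin{lemma}\label{lem:deform}
The conclusions of Lemma \ref{lem:Z} hold for some $\sigma$ whose Hodge group has Lie algebra $\so(T)$.
\end{lemma}

\begin{proof}
For smooth Lagrangians this is Voisin's stability theorem \cite{Voi}; we check that the isolated singularities do no harm. Choose a disc of periods $\sigma_t$ through $\sigma_A$ and through a very general period. Since $\dim Z\geq9$, the Hodge spectral sequence of $Z^0$ is finite-dimensional and degenerates in total degree at most $2$ \cite{Ohs}. By Deligne's length argument \cite[5.5]{Del}, it degenerates in these degrees for any deformation $Z^0_i$ over $\CC[t]/t^{i+1}$, and its terms are free modules.

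Suppose that $\iota|_{Z^0}$ extends to order $i$. The de Rham classes $\kappa(\sigma_t)$ and $\kappa(\partial_t\sigma_t)$ vanish on $Z_i^0$. By degeneration, the first fact shows that $Z_i^0$ is Lagrangian, so its normal bundle is its relative cotangent bundle. The second shows that the Kodaira--Spencer class of the ambient family has zero image in the first cohomology of this normal bundle. That image is $\pm(i+1)t^i$ times the obstruction to extending to order $i+1$ \cite[\S2]{Blo}. By freeness, the obstruction vanishes.

The space $Z$ has depth at least $3$, so taking direct images of structure sheaves extends these deformations to flat deformations of $Z$ and $\iota$. Artin approximation, applied to the Kuranishi family of $Z$ and the relative Douady space, gives a deformation over a small disc. Being a local complete intersection, finite over the target, and smooth and immersed off a finite set are open conditions. The cohomological identities persist because the total space retracts onto $Z$. In particular the nearby fibres are Lagrangian. Take a very general one.
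\end{proof}

From now on $S,J,K_2,K_3,Z$ denote these deformations. We write their symplectic forms as $\kappa(\sigma)=\sigma_S+\sigma_J+\sigma_2-\sigma_3$. Then $\Htr(S,\QQ)=T(2)$, the space $T$ with its form doubled. The algebra $\End(J)_\QQ$ is the centre of $C^+(T)$, an imaginary quadratic field. In particular $J$ is a simple fourfold.

Let $z=\iota_*[Z]$, and let $\gamma$ be the class of a smooth curve on $S$ which is twice a very ample divisor. Since $h_S^2>0$, we have $\gamma\cdot h_S\neq0$. Put $H_i=H^\bullet(K_i,\CC)$ for $i=2,3$. For $s\in H^2(S,\CC)$ and $j\in H^{\mathrm{ev}}(J,\CC)$, integrating $z\cdot s\cdot j$ over $S\times J$ gives a class on $K_2\times K_3$. It defines two operators
\[
a(s,j)\colon H_3\to H_2,\qquad b(s,j)\colon H_2\to H_3.
\]

\begin{lemma}\label{lem:trace}
For some $m\geq1$ and some $j_1,\dots,j_{2m}$, the operator
\[
a(\bar\sigma_S,j_1)\,b(\gamma,j_2)\,a(\gamma,j_3)\cdots b(\gamma,j_{2m})
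\]
has non-zero supertrace.
\end{lemma}

\begin{proof}
By weights we mean eigenvalues of $\mu$. The top weight spaces of $H_2$ and $H_3$ are the lines $\ell_2=\CC\sigma_2^{k-1}$ and $\ell_3=\CC\sigma_3^{k+1}$. Since $Z$ is Lagrangian, the push-forward of $z\cdot\sigma_3^{k+1}$ to $Y_0$ is $\Theta(\sigma_S+\sigma_J+\sigma_2)^{k+1}$. Its component along $\ell_2$ is
\[
\tbinom{k+1}2\,(h_S\sigma_J^2+2\sigma_Sh_J\sigma_J)\,\sigma_2^{k-1}.
\]
The first term shows that $a_0=a(\gamma,\bar\sigma_J^2)$ maps $\ell_3$ onto $\ell_2$. By conjugation and transposition, $b_0=b(\gamma,\sigma_J^2)$ maps $\ell_2$ onto $\ell_3$. Multiplication by $\sigma_J$ is injective on $H^{1,1}(J)$, so the second term is non-zero. Hence $a_1=a(\bar\sigma_S,j_1)$ maps $\ell_3$ onto $\ell_2$ for some $j_1\in H^{1,3}(J)$.

Let $R\subset\End(H_2\oplus H_3)$ be the algebra generated by the two projectors and all $a(\gamma,j)$ and $b(\gamma,j)$. We claim that $R$ contains the weight projector $\varpi$ onto $\ell_3$. This suffices: $a_1\varpi b_0$ has non-zero supertrace, and it is then a linear combination of operators as in the statement.

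The classes $z$ and $\gamma$ are $\so(T)$-invariant, so $\so(T)$ normalizes $R$ and its radical. Let $\bar H=\bar H_2\oplus\bar H_3$ be the graded module of the radical filtration. It is isomorphic to $H_2\oplus H_3$ as an $\so(T)$-module. Write $\bar H=\bigoplus E\otimes N_E$, where $E$ runs over the simple $R$-modules. Derivations of matrix algebras are inner, so $\so(T)$ acts on each summand through representations on $E$ and on $N_E$. The two projectors split $E=E_2\oplus E_3$ equivariantly.

The operator $b_0a_0$ is still non-zero on the top line of $\bar H_3$. Hence the top lines of $\bar H_2$ and $\bar H_3$ lie in the same summand $E\otimes N_E$, and $a_0$ is non-zero on $E$. As $a_0$ has weight $-4$, the action of $\so(T)$ on $E_i$ is non-trivial for some $i$. The top weight spaces of $E_i$ and $N_E$ are lines, since their tensor product is one.

The weight $-2$ part of $\so(T_\CC)$ has dimension $4$ and is irreducible under the centralizer of $\mu$. So in a non-trivial representation whose top weight space is a line, it maps that line onto a space of dimension $4$. If $N_E$ were non-trivial, the weight space of $H_i$ two below the top would thus have dimension at least $8$. But, with $2n=\dim K_i$, its dimension is
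\[
h^{2n-2,0}+h^{2n-1,1}+h^{2n,2}=b_2(K_i)=7.
\]
So $N_E$ is trivial, and hence one-dimensional. The projector onto the top line of $E_3$ therefore acts on $\bar H$ with rank one. Lift it to an idempotent of $R$ which commutes with $\mu$ and with the two projectors. The lift has rank one and is non-zero on $\ell_3$, so it is $\varpi$.
\end{proof}

Let $G=J^m$, with the sum $\sigma_G$ of the forms $\sigma_J$. Equip $Y=S\times G\times G$ with the symplectic form $\sigma_S\oplus\sigma_G\oplus(-\sigma_G)$.

\begin{proposition}\label{prop:lattice}
There is a lattice $M$ over a quantization of $Y$ such that some component of $[M]$ dominates $S$.
\end{proposition}

\begin{proof}
Quantize $S,J,K_2,K_3$ as in (Q1), with twists $h_S,h_J,h_2,0$. Lemma \ref{lem:quantize} gives a lattice $M_Z$ with cycle $z$, and (Q2) gives a lattice $M_\gamma$ on $S$ with cycle $\gamma$. Arrange $2m$ modules in a circle, alternately $M_Z$ and $M_Z^*$. Convolve neighbours alternately along $K_3$ and along $K_2$. Convolve every factor $S$ but the first with $M_\gamma$ or $M_\gamma^*$, according to its sign.

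By (Q3) we get a bounded coherent complex on $Y$, whose reduction is the same convolution of coherent sheaves. Its support lies in the image of a fibre product of Lagrangians, so it is isotropic. The middle-degree part $\lambda$ of the Chern character of the reduction is the corresponding contraction of the classes $z$ and $\gamma$. By Lemma \ref{lem:trace} and the Lefschetz trace formula, $\lambda\cdot\bar\sigma_S\neq0$.

Let $M^i$ be the $i$-th cohomology module modulo its $\hbar$-torsion. The reduction of a torsion module has zero class in $K$-theory, so $\lambda=\sum(-1)^i[M^i]$. A subvariety which does not dominate $S$ has class killed by $\bar\sigma_S$. Hence one of the $M^i$ has the required property.
\end{proof}

We will also need many elliptic fibrations on $S$. They are not required to have sections.

\begin{lemma}\label{lem:fibrations}
Given $k_0\geq1$, there is $k=l^2k_0\geq3$ for which $S$ has infinitely many elliptic fibrations with all fibres irreducible.
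\end{lemma}

\begin{proof}
Put $h=\theta_1(w_2)$, so that $h^2=4k$. The sublattice $\theta_1(w_1^\perp)\subset H^2(S,\ZZ)$ has discriminant $c=2^9$. Its orthogonal complement $\Omega$ is negative definite of rank $15$, and $c\NS(S)\subset\ZZ h\oplus\Omega\subset\NS(S)$. The discriminant of $\Omega$ divides $c$, so $\Omega$ belongs to a finite list independent of $k$.

For each $\Omega$ in the list, rational points are dense in the sphere of vectors of square $-4k_0$. Choose two distinct such points $\omega,\omega'$ such that $y\cdot\omega$ and $y\cdot\omega'$ are non-zero and of the same sign, for each of the finitely many $y\in c^{-1}\Omega$ with $-2\leq y^2<0$. Then choose one $l\geq2$ such that, in all cases, $l\omega,l\omega'\in\Omega$ and $|y\cdot l\omega|,|y\cdot l\omega'|>c$.

The classes $D=h+l\omega$ and $D'=h+l\omega'$ are isotropic. Write a $(-2)$-class as $\rho=\frac acD+y$, with $a\in\ZZ$ and $y\in c^{-1}\Omega$. Then
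\[
-2=\tfrac{2a}c\,(\rho\cdot D)+y^2,\qquad\rho\cdot D=y\cdot l\omega.
\]
If $a>0$ and $\rho\cdot D\leq0$, then $-2\leq y^2<0$ and $|y\cdot l\omega|\leq c$, which is excluded. The same applies to $D'$. If $a=0$, then $\rho\cdot D$ and $\rho\cdot D'$ are non-zero and of the same sign. So no hyperplane $\rho^\perp$ contains $D$ or $D'$, or separates them. Up to sign and the Weyl group, both classes are therefore nef, and they define distinct elliptic fibrations with irreducible fibres.

The Jacobian of the first has Mordell--Weil rank $14$. Translation by a section of infinite order is an automorphism of $S$ acting parabolically on $\NS(S)$, and the orbit of the second fibration is infinite.
\end{proof}

\section{Hyperholomorphic sheaves}

Let $X$ be a compact manifold of complex dimension $2n$ with a hyper-K\"ahler metric, not necessarily irreducible. Let $I_1,I_2,I_3$ be its complex structures and $\omega_1,\omega_2,\omega_3$ its K\"ahler forms. For $\alpha\in H^4(X,\RR)$ put
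\[
\delta(\alpha)=\int_X\alpha\,(\omega_1^{2n-2}-\omega_2^{2n-2}).
\]
This vanishes on $\mathrm{SU}(2)$-invariant classes. The next lemma is essentially due to Verbitsky \cite[\S\S2--3]{Ver}.

\begin{lemma}\label{lem:defect}
On $(X,I_1)$, let $C$ be a subvariety of codimension $2$, and let $\cG$ be a stable reflexive sheaf of slope zero. Then $\delta([C])\geq0$ and $\delta(\ch_2\cG)\leq0$. If $\delta([C])=0$, then $C$ is analytic for all induced complex structures. If $\delta(\ch_2\cG)=0$, then for each induced complex structure there is a reflexive sheaf with the same $\ch_2$.
\end{lemma}

\begin{proof}
The statements on $C$ are Wirtinger's inequality for $I_2$ and its equality case. The sheaf $\cG$ has an admissible Hermite--Einstein metric \cite{BS}, whose Chern--Weil currents represent $\ch_1$ and $\ch_2$ \cite{SW}. Its curvature is primitive of type $(1,1)$ for $I_1$. Split it into parts $\Omega_+$ and $\Omega_-$, invariant and anti-invariant under $I_2$. For $I_2$, the first is primitive of type $(1,1)$ and the second has type $(2,0)+(0,2)$. By the pointwise Hodge--Riemann relations, $\delta(\ch_2\cG)$ is a negative multiple of $\|\Omega_-\|^2$. If it vanishes, the curvature is $\mathrm{SU}(2)$-invariant, and so are $c_1$ and $c_2$. Verbitsky's theorem \cite[Theorem 3.19 and \S3]{Ver} states that such a stable reflexive sheaf is hyperholomorphic: its connection defines a reflexive sheaf, with an admissible metric, for every induced complex structure.
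\end{proof}

Let $S'$ be a K3 surface, and let $V\subset H^2(S',\QQ)$ be a subspace of signature $(3,5)$ which is orthogonal to no integral $(-2)$-class. Assume that the period $p_0$ of $S'$ lies in $V_\RR$. Let $W$ be a spin module and $X=S'\times B_{p_0}$. Then $\so(V)$ acts on $H^\bullet(X,\QQ)$ by derivations.

For a positive $3$-space $P\subset V_\RR$, the action of $\so(P)$ makes $W_\RR$ a quaternionic vector space, and we may choose an invariant flat metric on the torus. If $P$ is spanned by $p_0$ and a K\"ahler class of $S'$, we obtain a hyper-K\"ahler metric on $X$, which we call \emph{adapted to $P$}. Its twistor fibres are products $S_p\times B_p$ with $p\subset P$, where $S_p$ is a marked K3 surface of period $p$.

Call a positive plane or $3$-space $P$ \emph{generic} if every class in $H^\bullet(X,\QQ)$ killed by $\so(P)$ is killed by $\so(V)$.

\begin{proposition}\label{prop:twistor}
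Let $\alpha\in H^4(X,\QQ)$ be $\so(V)$-invariant. Suppose that, for a metric adapted to a generic $3$-space, there is a semistable reflexive sheaf $\cH$ of slope zero such that $\ch_2(\cH)-\alpha$ is the class of an effective cycle, possibly zero. Then for every period $p$ of $V$ there is a marked K3 surface $S_p$ such that $\alpha$ is a rational combination of classes $\ch_2$ of coherent sheaves on $S_p\times B_p$.
\end{proposition}

\begin{proof}
Let $\cG_i$ be the reflexive hulls of the Jordan--H\"older factors of $\cH$. Then $\sum\ch_2(\cG_i)=\alpha+[C]$ with $C$ effective. As $\delta(\alpha)=0$, equality holds in Lemma \ref{lem:defect} for each $\cG_i$ and each component of $C$. This proves the assertion for all periods in the given $3$-space.

Suppose that the assertion holds for a generic plane $p$, and let $P\supset p$ be a positive $3$-space. The surface $S_p$ has no $(-2)$-curves. So it is determined by $p$ within a component of the marked moduli space, and $P$ contains a K\"ahler class. All Hodge classes on $S_p\times B_p$ are $\so(V)$-invariant. In particular all sheaves have degree zero, and there are no divisors. The class $\ch_2$ of any coherent sheaf is therefore a combination of classes $[C]$ and $\ch_2(\cG)$ as in Lemma \ref{lem:defect}, and $\delta$ vanishes on each of them. So the assertion holds for all periods in $P$.

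Any period $p$ lies in a generic $3$-space, obtained by adding a very general positive vector of $p^\perp$. It remains to join any two generic $3$-spaces by a chain in which neighbours share a generic plane. All but countably many planes in a generic $3$-space $P$ are generic, since the rotations of two distinct planes generate $\so(P)$. Call a tuple of vectors \emph{free} if its coordinates are algebraically independent over $\QQ$. A positive plane spanned by a free pair is generic.

Start from a generic plane $\langle u,u'\rangle\subset P$, and add a free vector $y_1$ to get a positive $3$-space. Changing the basis $u,u'$, we may assume that $\langle u,y_1\rangle$ is generic. Replace $u'$ by a nearby $y_2$, and then $u$ by a nearby $y_3$, with $(y_1,y_2,y_3)$ free. This joins $P$ to the span of a free triple. Two nearby free triples are joined by replacing one vector at a time, passing through a third nearby triple independent of both. We conclude because the manifold of positive $3$-spaces is connected.
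\end{proof}

\section{A Fourier--Mukai transform}

We now construct a sheaf to which Proposition \ref{prop:twistor} applies.

\begin{theorem}\label{thm:transform}
For every $k_0\geq1$ there are $S',V,W,\alpha$ satisfying the hypotheses of Proposition \ref{prop:twistor}, with $V\cong\U^{\oplus3}\oplus\langle-2,-k_0\rangle$, such that the map $V\to\bigwedge^2W$ induced by $\alpha$ is non-zero.
\end{theorem}

\begin{proof}
Choose $k$ as in Lemma \ref{lem:fibrations}. Let $Y=S\times G\times G$ and $M$ be as in Proposition \ref{prop:lattice}, and let $2n=\dim Y$. Let $L_i$ be the components of $[M]$, with $L_0$ dominating $S$. We identify $T$ with $\Htr(S,\QQ)$, and again write $\kappa\colon T\to H^2(Y,\QQ)$ for the equivariant map which takes $\sigma$ to the symplectic form.

\smallskip\noindent\emph{Step 1: a Lagrangian fibration.}
No $L_i$ maps to a point of $S$, since $G\times G$ has no isotropic subvariety of dimension $n$. By Lemma \ref{lem:fibrations} we can therefore choose an elliptic fibration $S\to\PP^1$ with irreducible fibres such that every $L_i$ dominates $\PP^1$. Let $D$ be the class of a fibre.

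The identity component of the stabilizer of $L_0$ in $G\times G=J^{2m}$ is an isotropic abelian subvariety. It corresponds to a subspace of $K^{2m}$, where $K=\End(J)_\QQ$. An element $x\in K$ multiplies the two components of $\sigma_J\in\bigwedge^2\Delta\oplus\bigwedge^2\Delta^\vee$ by $x^2$ and $\bar x^2$. So this subspace is isotropic for $\sum(x_i^2-y_i^2)$. Any such subspace meets trivially one of the $2^m$ subspaces $\{y_i=\pm x_i\}$. After changing the signs of some coordinates, we may thus assume that the stabilizer meets the diagonal of $G\times G$ in a finite group. Define
\[
\pi\colon Y\to Q=\PP^1\times G
\]
by the elliptic fibration and the difference map. This is a Lagrangian fibration.

Suppose that $\pi(L_i)$ has codimension $c>0$. Since $L_i$ is Lagrangian, the tangent spaces to a general fibre of $L_i\to\pi(L_i)$ are identified by the symplectic form with the conormal space of $\pi(L_i)$. They are constant, so the fibre is a union of translates of a $c$-dimensional abelian subvariety of $E\times G$, where $E$ is an elliptic fibre. This subvariety does not contain $E$, because $L_i$ dominates $\PP^1$. As $\Hom(E,G)=0$, it lies in $G$. There are countably many abelian subvarieties, so one of dimension $c$ stabilizes $L_i$. We conclude that $L_0$ dominates $Q$. Since $J$ is a simple fourfold, we also conclude that $c\geq4$ for each $L_i$ which does not dominate $Q$.

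\smallskip\noindent\emph{Step 2: the sheaf.}
Apply Proposition \ref{prop:Langton}, with $\eta$ the sum of $D$ and a polarization of the factor $G$ of $Q$. Pull the resulting sheaf $F$ back by the isogeny $(b,g)\mapsto N(g+b,g-b)$ of $G\times G$. The conclusions of the proposition are preserved, since the largest subsheaf maximizing $d$ descends along a Galois cover. For divisible $N$, the component of $\beta$ on $G\times G$ becomes integral, and we remove it by tensoring $F$ with a line bundle. We keep the same notation. Now $\beta\in\NS(S)_\QQ$, the map $\pi$ forgets the second factor $G$, and $\eta=D+\theta$ for a polarization $\theta$ of the first. The component of $\kappa(x)$ on $G\times G$ lies in $H^1(G)\otimes H^1(G)$.

Choose coprime integers $r>0$ and $\chi$ with $\chi=r\,\beta\cdot D$. Let $S'$ be the moduli space of stable sheaves on $S$ with Mukai vector $(0,rD,\chi)$. It is a K3 surface, locally isomorphic to $S$ over $\PP^1$. The twisted universal sheaf $\cP$ on $S\times_{\PP^1}S'$ is flat over both factors and defines a derived equivalence \cite{Bri,Cal}. We normalize rational Chern characters of twisted sheaves by means of a fixed twisted bundle on $S'$, so that they are Hodge classes. Then $\cP$ induces a Hodge isometry $\phi$ of rational Mukai lattices \cite{Huy}.

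Put $B=G\times\hat G$ and $X=S'\times B$. Let $\Phi$ be the Fourier--Mukai transform from $Y$ to $X$ over $Q$ whose kernel is the product of $\cP$ and the Poincar\'e bundle. Let $\bar F$ be the quotient of $F$ by its torsion over $\cO_Q$, and put
\[
\cE=R^0\Phi(\bar F).
\]
The kernel is flat over $Y$, so $\cE$ has no torsion over $\cO_Q$. It is non-zero and locally free on the generic fibre, so it is a torsion-free twisted sheaf. By purity and Step 1, $F$ and $\bar F$ agree over the complement of a set of codimension $4$ in $Q$. Every component of the support of $\bar F$ is generically finite over $Q$. Hence, for $i\geq1$ and $F'\subset\bar F$, the sheaf $R^i\Phi(F')$ is supported in codimension at least $i+1$.

\smallskip\noindent\emph{Step 3: the action of $\so(V)$.}
By the choice of $\chi$, the isometry $\phi\circ e^{-\beta}$ takes $H^0(S)\oplus T\oplus H^4(S)$ to classes of rank zero. The image is the graph of a linear form on a subspace $V\subset H^2(S',\QQ)$. So there is $\beta'\in\NS(S')_\QQ$ such that $\psi=e^{\beta'}\circ\phi\circ e^{-\beta}$ maps $H^0(S)\oplus T\oplus H^4(S)$ isometrically onto $V$. We absorb the factor $e^{\beta'}$ into the Chern characters of twisted sheaves on $X$. Put $f=\psi(\pt)$ and $e=-\psi(1)$, and identify $T$ with its image. Then $e^2=f^2=0$, $e\cdot f=1$, and
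\[
V=T(2)\oplus\langle e,f\rangle\cong\U^{\oplus3}\oplus\langle-2,-k_0\rangle.
\]
The class $f$ is $r$ times the fibre class of $S'$, and $T$ is its transcendental part. The fibres are irreducible, so no $(-2)$-class is orthogonal to $V$.

Let $\Psi\colon H^\bullet(Y)\to H^\bullet(X)$ be the product of $\psi$ and the Fourier transform in the last factor. Then
\begin{equation}\label{eq:GRR}
\ch(\Phi(F'))\sqrt{\td_X}=\Psi(v(F')).
\end{equation}
Write $W=H^1(B,\QQ)=W_+\oplus W_-$, with $W_+=H^1(G,\QQ)$ and $W_-=W_+^\vee$. The Fourier transform turns exterior multiplication into contraction. Therefore $\Psi$ turns multiplication by $\kappa(x)$, for $x\in T$, into a derivation $N_x$ of $H^\bullet(X)$. It kills $V^\perp$, $f$ and $W_+$. It sends $e$ to $-x$ and $y\in T$ to $(x\cdot y)f$, and it maps $W_-$ to $W_+$ by a non-zero multiple of $\kappa_J(x)^{\oplus m}$. Likewise, $\Psi$ turns the operator $\frac12\deg-n$ into the derivation $\mathsf h$ acting by $1$ on $f$, by $-1$ on $e$, by $0$ on $\langle e,f\rangle^\perp$, and by $\pm\frac12$ on $W_\pm$.

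On $V$, the operators $\so(T)$, $\mathsf h$ and $N_x$ span the parabolic subalgebra of $\so(V)$ stabilizing $\QQ f$. Both components of $\kappa_J$ are non-zero multiples of Clifford multiplication. So $W_\CC$ is a sum of restrictions of half-spin representations to this subalgebra. A representation of a parabolic subalgebra has at most one extension to $\so(V_\CC)$, so the extension is rational. Thus $W$ is a spin module, and $B=B_{p_0}$ for the period $p_0$ of $S'$.

Let $L\subset Y$ be a Lagrangian subvariety. The Hodge structure $T$ is irreducible, so $\kappa(T)\cdot[L]=0$. Hence $\Psi[L]$ is killed by all $N_x$ and by $\mathsf h$. By highest weight theory,
\begin{equation}\label{eq:inv}
\Psi[L]\ \text{ is $\so(V)$-invariant}.
\end{equation}
The Todd class of $X$ is invariant as well, and $v(F)$ is a sum of such classes $[L]$. Let $\alpha_i\in H^{2i}(X,\QQ)$ be the components of the invariant class $\Psi(v(F))/\sqrt{\td_X}$. By \eqref{eq:GRR} and Step 2,
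\begin{equation}\label{eq:ch}
\operatorname{rk}\cE=\alpha_0>0,\qquad\ch_1(\cE)=\alpha_1,\qquad\ch_2(\cE)=\alpha_2+[C],
\end{equation}
where $C$ is the effective cycle of codimension $2$ defined by $R^1\Phi(\bar F)$.

The map $V\to\bigwedge^2W$ induced by $\alpha_2$ is non-zero. Indeed, its value on $f$ is, up to sign, the K\"unneth component of $v(F)$ in $H^0(S)\otimes H^2(G)\otimes H^{\mathrm{top}}(G)$. This component is detected by the intersection number with $\pt\cdot\theta^{n-2}$. Each $L_i$ contributes a non-negative number. The contribution of $L_0$ is positive, because $L_0$ is generically finite onto a divisor of $S\times G$ which dominates $S$.

\smallskip\noindent\emph{Step 4: the metrics.}
The Hodge class $\theta\in\bigwedge^2W_+$ is killed by $\so(T)$ and by all $N_x$, and it has $\mathsf h$-weight $1$. So there is an equivariant map $\nu\colon V\to\bigwedge^2W$ with $\nu(f)=r\theta$, and $\nu(e)\in\bigwedge^2W_-$. For $\varepsilon>0$ let $P_\varepsilon$ be the span of $p_0$ and $f+\varepsilon e$.

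Consider the quaternionic structure on $W_\RR$ defined by $P_\varepsilon$. The form $\nu(f+\varepsilon e)$ is invariant under $I_1$ and anti-invariant under $I_2$, so its associated symmetric form is invariant under both. The tangent spaces of $G$ and $\hat G$ are orthogonal for it, and it is positive on the first. They are exchanged by $I_2$, which conjugates $\mathsf h$ to $-\mathsf h$. So the symmetric form is positive definite. On $S'$, the class $f+\varepsilon e$ is ample for small $\varepsilon$, as the fibres are irreducible. Therefore
\[
\omega_\varepsilon=r\eta+\varepsilon\zeta,\qquad\zeta=e+\nu(e),
\]
is the K\"ahler class of a metric adapted to $P_\varepsilon$. Here $\eta$ is pulled back from $Q$ to $X$. Note that $\eta^{n+1}=\zeta^{n+1}=0$.

If $\varepsilon$ is irrational, then $P_\varepsilon$ is generic. Indeed, the annihilator of a rational class killed by $\so(P_\varepsilon)$ is a rational subalgebra of $\so(V)=\bigwedge^2V$. It contains $\so(T)$ by Lemma \ref{lem:deform}. Its real span then contains $x\wedge(f+\varepsilon e)$ for all $x\in T$. By rationality it contains $x\wedge f$ and $x\wedge e$, and these generate $\so(V)$.

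\smallskip\noindent\emph{Step 5: semistability.}
Invariant classes in $H^2(X)$ have degree zero for every $\omega_\varepsilon$. So $\cE$ has slope zero, and it also has degree zero on the fibres of $X\to Q$. We show that it is $\omega_\varepsilon$-semistable for all small $\varepsilon$.

On the geometric generic fibre, $\bar F$ has finite length. There $\cE$ is an iterated extension of transforms of points, which are slope stable bundles of degree zero. So a saturated subsheaf $\cE'\subset\cE$ has fibre degree at most zero.

Suppose first that the fibre degree is negative. Fix a rational ample class $\omega=\omega_{\varepsilon_0}$. The numbers $\ch_1(\cE')\,\eta^j\omega^{2n-1-j}$ are bounded above independently of $\cE'$, and they vanish for $j>n$. For $j=n$ they are negative and lie in a discrete subgroup of $\RR$. Expanding $(\eta+t\omega)^{2n-1}$ shows that all these subsheaves have negative $\omega_\varepsilon$-degree once $\varepsilon$ is small.

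Suppose now that the fibre degree is zero. By induction on the length, $\cE'$ is itself an iterated extension of transforms of points on the geometric generic fibre. By full faithfulness it is there the transform of a subsheaf of $\bar F$. Extend this to $F'\subset\bar F$ so that $\bar F/F'$ has no torsion over $\cO_Q$. Then $R^0\Phi(\bar F/F')$ is torsion-free, so $R^0\Phi(F')$ is saturated in $\cE$ and equals $\cE'$. We compute $\ch_1(\cE')$ from \eqref{eq:GRR}. The class $\Psi(v_{n+i}(F'))$ has $\mathsf h$-weight $i$, and the weights on $H^2(X)$ are at most $1$. The term $i=0$ is invariant by \eqref{eq:inv}, so it has degree zero. The weight $1$ part of $H^2(X)$ is $H^2(Q)$, and the term $i=1$ contributes $r\,\pi_*v_{n+1}(F')$, since the kernel has rank $r$. As $\zeta^{n+1}=0$, the degree of $\cE'$ is a positive multiple of
\[
\int_Q\pi_*v_{n+1}(F')\,\eta^{n-1}=d(F').
\]
This is at most zero by Proposition \ref{prop:Langton}, because $d$ vanishes on the kernel of $F\to\bar F$.

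\smallskip
To finish, take $\varepsilon$ small and irrational, and let $\cH=(\cE\otimes\cE^\vee)^{\vee\vee}$. This is an untwisted reflexive sheaf of slope zero. It is semistable by the tensor product theorem, applied on a finite cover of $S'$ which kills the Brauer class. Put $\alpha=2\alpha_0\alpha_2-\alpha_1^2$. Reflexive sheaves are locally free in codimension $2$, so \eqref{eq:ch} shows that $\ch_2(\cH)-\alpha$ is effective. The invariant class $\alpha_1$ has no component in $V$. Hence $\alpha$ induces on $V$ the same map as $2\alpha_0\alpha_2$, which is non-zero by Step 3.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Embed $\Htr(S,\QQ)$ in $\U^{\oplus4}\oplus\langle-2\rangle$. Its orthogonal complement contains a vector whose square is a positive integer $k_0$. By Witt's theorem, $\Htr(S,\QQ)$ then embeds in $V=\U^{\oplus3}\oplus\langle-2,-k_0\rangle$. Let $p$ be the resulting period, and apply Theorem \ref{thm:transform} and Proposition \ref{prop:twistor}. Both $S_p$ and $B_p$ are projective, so the class $\alpha$ is algebraic on $S_p\times B_p$. The Hodge isometry $\Htr(S,\QQ)\cong\Htr(S_p,\QQ)$ is algebraic by \cite{Bus,Huy}. We conclude by Proposition \ref{prop:motives}.
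\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Hodge}]
We may assume $n\geq2$. The algebraic part of the Markman--Mukai lattice of $X$ is indefinite of rank at least $17$, and its discriminant group has at most $7$ generators. By Nikulin's criterion it contains a unimodular hyperbolic plane. Hence $X$ is birational to a moduli space of stable sheaves on a K3 surface $S$ with the same transcendental lattice \cite[Proposition 4]{Add}. Birational hyper-K\"ahler varieties have isomorphic motives \cite{Rie}, and the motive of the moduli space is a summand of a sum of Tate twists of motives of powers of $S$ \cite{Bul}. Now apply Theorem \ref{thm:K3}.
\end{proof}

For the remaining deformation type we use twists of Lagrangian fibrations.

\begin{lemma}\label{lem:OG10}
Let $X$ be a projective manifold of $\mathrm{OG10}$-type satisfying \eqref{eq:star}. There are a projective K3 surface $S$ satisfying \eqref{eq:star} and an algebraic cycle inducing an isomorphism $\Htr(S,\QQ)\to\Htr(X,\QQ)$.
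\end{lemma}

\begin{proof}
Choose $S$ with $\Htr(S,\QQ)$ Hodge isometric to $\Htr(X,\QQ)$, and let $X_0$ be O'Grady's tenfold attached to $S$. The Mukai homomorphism is an algebraic Hodge isometry $\Htr(S,\QQ)\to\Htr(X_0,\QQ)$ \cite{PR}. These Hodge structures are irreducible, so it suffices to find a correspondence from $X_0$ to $X$ which is non-zero on $H^{2,0}$.

Mark $X_0$ and $X$ in the same component of the moduli space. By Witt's theorem, a rational isometry takes the first period to the second. Choose a hyperbolic plane in $\NS(X_0)_\QQ$. Composing with an isometry of this plane, we may assume that the determinant and the spinor norm are trivial. The isometry is then a product of Eichler transvections along the two isotropic lines of the plane. This reduces us to two projective manifolds with periods $\sigma$ and $\sigma+tf$, where $f$ is rational, isotropic and orthogonal to $\sigma$.

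By the Torelli theorem, marked manifolds in one component with the same period are birational. We may choose the first so that $\pm f$ defines a Lagrangian fibration $X'\to\PP^5$ \cite{MO}. Its degenerate twistor deformations are K\"ahler \cite{SV} and realize all periods $\sigma+tf$. So we may take the second to be one of them, $X''$, which is a Tate--Shafarevich twist of $X'$ \cite{AR}. Over an open subset of $\PP^5$, both are torsors under the same abelian scheme, a quotient of the cotangent bundle. Multisections give finite \'etale maps from both torsors to this scheme. Its canonical symplectic form pulls back to non-zero multiples of the forms of $X'$ and $X''$, modulo forms from the base. The closure of the fibre product of the two maps is the required correspondence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the type $\mathrm{K3}^{[n]}$ this is part of Corollary \ref{cor:Hodge}. In the other cases there are a K3 surface $S$ satisfying \eqref{eq:star} and an algebraic isomorphism $\Htr(S,\QQ)\to\Htr(X,\QQ)$. For $\mathrm{OG10}$ this is Lemma \ref{lem:OG10}, and for $\mathrm{Kum}^n$ it is \cite[\S4]{FV} or \cite[Theorem 1.1]{Flo}. By Theorem \ref{thm:K3}, the Hodge classes in $\Htr(X,\QQ)^{\otimes j}$ are algebraic on $X^j$. By the Lefschetz theorem on divisors, so are those in $H^2(X,\QQ)^{\otimes j}$. Polarizable Hodge structures are semisimple, so every Hodge class in $A_2^{2j}(X^r)$ is a sum of pull-backs of such classes along coordinate maps $X^r\to X^j$.
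\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Tate}]
The Mumford--Tate conjecture holds for $X$ by \cite[Theorem 1.18]{FFZ}. It implies semisimplicity. It also identifies the Tate classes on powers of $X$, over a finite extension of the ground field, with the $\QQ_\ell$-span of the Hodge classes. These are algebraic by Corollary \ref{cor:Hodge}, and averaging under the Galois group descends the cycles.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AR} A. Abasheva, V. Rogov, \emph{Shafarevich--Tate groups of holomorphic Lagrangian fibrations}, arXiv:2112.10921.
\bibitem{Add} N. Addington, \emph{On two rationality conjectures for cubic fourfolds}, Math. Res. Lett. 23 (2016).
\bibitem{And} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, 2004.
\bibitem{BS} S. Bando, Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in Geometry and analysis on complex manifolds, 1994.
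\bibitem{BG} V. Baranovsky, V. Ginzburg, \emph{Chern character of quantizable sheaves}, preprint.
\bibitem{Blo} S. Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent. Math. 17 (1972).
\bibitem{Bot} A. Bottini, \emph{Towards a modular construction of OG10}, Compos. Math. 160 (2024).
\bibitem{Bri} T. Bridgeland, \emph{Fourier--Mukai transforms for elliptic surfaces}, J. reine angew. Math. 498 (1998).
\bibitem{BF} R.-O. Buchweitz, H. Flenner, \emph{The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah--Chern character}, Adv. Math. 217 (2008).
\bibitem{Bul} T.-H. B\"ulles, \emph{Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. 161 (2020).
\bibitem{Bus} N. Buskin, \emph{Every rational Hodge isometry between two K3 surfaces is algebraic}, J. reine angew. Math. 755 (2019).
\bibitem{CRV} D. Calaque, C. Rossi, M. Van den Bergh, \emph{C\u ald\u araru's conjecture and Tsygan's formality}, Ann. of Math. 176 (2012).
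\bibitem{Cal} A. C\u ald\u araru, \emph{Nonfine moduli spaces of sheaves on K3 surfaces}, Int. Math. Res. Not. (2002).
\bibitem{DS} A. D'Agnolo, P. Schapira, \emph{Quantization of complex Lagrangian submanifolds}, Adv. Math. 213 (2007).
\bibitem{Del} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).
\bibitem{Flo} S. Floccari, \emph{K3 surfaces associated with varieties of generalized Kummer type}, arXiv:2501.02315.
\bibitem{FF} S. Floccari, L. Fu, \emph{On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type of dimension divisible by four}, arXiv:2610.31740.
\bibitem{FFZ} S. Floccari, L. Fu, Z. Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, Commun. Contemp. Math. 23 (2021).
\bibitem{FV} S. Floccari, M. Varesco, \emph{Algebraic cycles on hyper-K\"ahler varieties of generalized Kummer type}, arXiv:2308.04865.
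\bibitem{FMW} R. Friedman, J. Morgan, E. Witten, \emph{Vector bundles over elliptic fibrations}, J. Algebraic Geom. 8 (1999).
\bibitem{Ham} H. Hamm, \emph{Lokale topologische Eigenschaften komplexer R\"aume}, Math. Ann. 191 (1971).
\bibitem{HS} M. Hartlieb, S. Shah, \emph{Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations}, arXiv:2608.13403.
\bibitem{Huy} D. Huybrechts, \emph{Motives of isogenous K3 surfaces}, Comment. Math. Helv. 94 (2019).
\bibitem{KW} A. Kapustin, E. Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, Commun. Number Theory Phys. 1 (2007).
\bibitem{KS} M. Kashiwara, P. Schapira, \emph{Deformation quantization modules}, Ast\'erisque 345 (2012).
\bibitem{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem{LL} E. Looijenga, V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).
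\bibitem{Low} W. Lowen, \emph{Hochschild cohomology, the characteristic morphism and derived deformations}, Compos. Math. 144 (2008).
\bibitem{Mar} E. Markman, \emph{The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians}, J. Eur. Math. Soc. 25 (2023).
\bibitem{MO} G. Mongardi, C. Onorati, \emph{Birational geometry of irreducible holomorphic symplectic tenfolds of O'Grady type}, Math. Z. 300 (2022).
\bibitem{Ohs} T. Ohsawa, \emph{Hodge spectral sequence on compact K\"ahler spaces}, Publ. RIMS 23 (1987).
\bibitem{OAI1} OpenAI, \emph{Algebraicity of Kuga--Satake correspondences for K3 surfaces}, preprint, withdrawn 7 October 2026.
\bibitem{OAI2} OpenAI, \emph{A conditional reduction for algebraic Kuga--Satake correspondences}, preprint, 2026.
\bibitem{PR} A. Perego, A. Rapagnetta, \emph{Deformation of the O'Grady moduli spaces}, J. reine angew. Math. 678 (2013).
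\bibitem{PS} P. Polesello, P. Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004).
\bibitem{Rie} U. Rie\ss, \emph{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math. 145 (2014).
\bibitem{SW} B. Sibley, R. Wentworth, \emph{Analytic cycles, Bott--Chern forms, and singular sets for the Yang--Mills flow on K\"ahler manifolds}, Adv. Math. 279 (2015).
\bibitem{SV} A. Soldatenkov, M. Verbitsky, \emph{Hermitian-symplectic and K\"ahler structures on degenerate twistor deformations}, preprint, 2024.
\bibitem{Tod} Y. Toda, \emph{Deformations and Fourier--Mukai transforms}, J. Differential Geom. 81 (2009).
\bibitem{Var} M. Varesco, \emph{The Hodge conjecture for powers of K3 surfaces of Picard number 16}, arXiv:2203.09778.
\bibitem{Ver} M. Verbitsky, \emph{Hyperholomorphic sheaves and new examples of hyperk\"ahler manifolds}, in D. Kaledin, M. Verbitsky, Hyperk\"ahler manifolds, International Press, 1999.
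\bibitem{Voi} C. Voisin, \emph{Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, in Complex projective geometry, LMS Lecture Note Ser. 179, 1992.
\bibitem{WW} X. Wen, Y. Wen, \emph{On the Hodge conjecture for hyper-K\"ahler varieties of generalized Kummer type: the remaining cases}, arXiv:2612.01140.
\bibitem{Yos} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
\bibitem{Zar} Yu. Zarhin, \emph{Hodge groups of K3 surfaces}, J. reine angew. Math. 341 (1983).
\end{thebibliography}

\end{document}
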